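# The Gumbel law and localization at the edge of one-dimensional random band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be an $N\times N$ Gaussian band matrix of bandwidth $W$. Throughout the subcritical range $\log^2N\le W\ll N^{5/6}$, we prove that the largest eigenvalues converge to a Poisson process and that the largest one obeys the Gumbel law. The corresponding eigenvectors are localized, with an explicit $\operatorname{sech}^2$ profile. We also determine the Lifshitz tail of the density of states, including its constant.

## 1. Introduction and results

**The model.** Let $f$ be an even probability density of bounded variation, supported in $[-1,1]$ and bounded below by a positive constant near $0$. Let $\sigma^2$ be its variance. On the circle $\mathbb Z_N$ put $S_{xy}=f((x-y)/W)/\sum_zf(z/W)$. Let $H$ be the centred Gaussian matrix, real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), with
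$$\mathbb E H_{xy}H_{x'y'}=S_{xy}\big(\delta_{xy'}\delta_{yx'}+1_{\beta=1}\delta_{xx'}\delta_{yy'}\big).$$
Its eigenvalues are $\lambda_1\ge\lambda_2\ge\cdots$, with unit eigenvectors $u_j$.

**Previous results.** Following Silvestrov [Si], Sodin [So] located the edge transition at $W\asymp N^{5/6}$, for unimodular entries. Above it he proved the Tracy–Widom law. Below it he proved a law of large numbers for the eigenvalues within $O(W^{-4/5})$ of the edge, and an upper bound $Ce^{-cx^{5/4}}$ on the tail of the limiting counting function. He noted that this "is not sufficiently precise to deduce convergence to a max-stable law".

Liu and Zou [LZ1–LZ3] treated the critical regime and general profiles. Below the transition they proved that the correlation measures factorize, in a window that contains a diverging number of eigenvalues. They leave the Gumbel law open and give numerical evidence for it and for localization [LZ3, §6]. Fyodorov and Le Doussal [FL] predicted the constant in the tail for $\beta=2$, from a conjectured link with Painlevé I.

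For eigenvectors, Yang and Yin [YY] proved edge delocalization above the transition. Drogin [D] proved localization on the scale $W^2$, which is informative only for $W\ll N^{1/2}$. Fan and Zou [FZ] proved Poisson statistics in the bulk for $W^2\log N\ll N$.

**New results.** Put $\psi_*(y)=\frac14\operatorname{sech}^2(y/2)$.

**Theorem 1.** *Let $\log^2N\le W\ll N^{5/6}$. If $f$ is Lipschitz on $\mathbb R$, it suffices that $\log N\ll W\ll N^{5/6}$. Put*
$$\mathcal L=\log\frac N{W^{6/5}},\qquad t=\Big(\frac{5\mathcal L}{12\beta\sigma W}\Big)^{4/5},\qquad \ell=\frac{\sigma W}{2t^{1/4}}\asymp\frac{W^{6/5}}{\mathcal L^{1/5}}.$$
*There are deterministic $E_N=2+(1+o(1))t$ and random sites $x_j$ with the following properties.*

*(a) The points $\big(x_j/N,\ \frac{5\mathcal L}{4t}(\lambda_j-E_N)\big)$ converge in law to the Poisson process on $[0,1]\times(-\infty,\infty]$ with intensity $dy\,e^{-s}ds$. In particular,*
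$$\mathbb P\Big(\lambda_1\le E_N+\frac{4t}{5\mathcal L}\,s\Big)\to e^{-e^{-s}}.$$

*(b) For each fixed $j$, the measure $\sum_x|u_j(x)|^2\delta_{(x-x_j)/\ell}$ converges weakly, in probability, to $\psi_*(y)\,dy$.*

For general $t=t_N>0$ we use the condition
$$Wt^{5/4}\to\infty\quad\text{and}\quad t^{1/4}\log W\to0\ \ (\text{only }t\to0\text{ if }f\text{ is Lipschitz}).\tag{1.1}$$

**Theorem 2.** *Assume (1.1) and $N\ge W^{6/5}(Wt^{5/4})^3$. Then*
$$\mathbb E\,\#\{j:\lambda_j>2+t\}=\frac N{W^{6/5}}\exp\Big(-\big(\tfrac{12}5+o(1)\big)\beta\sigma Wt^{5/4}\Big).$$

For the flat profile ($\sigma=3^{-1/2}$) and $\beta=2$, the constant is $8\sqrt3/5$, the value predicted in [FL]. Theorem 1 reaches the threshold $N^{5/6}$ with no loss, not even a logarithm. We treat only Gaussian entries, and we identify $E_N$ explicitly only to first order.

**Method.** We first prove a local law whose failure probability is much smaller than the probability of an outlier. Gaussian integration by parts then shows that the mass profile of an outlier solves $-Q''+Q=Q^2$. This gives the shape, the upper bound on the tail, and a substitute for Minami's estimate. A count of cubic maps gives the matching lower bound. Finally, Ehrhard's inequality turns these logarithmic asymptotics into a Gumbel limit.

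The Chebyshev expansion and its spanning-tree bound come from [FS, So, LZ2, LZ3]. The lower bound is a rigorous form of Lipatov's instanton heuristic [L]. The use of Ehrhard concavity for convex functionals follows [PV]. An analogue of Theorem 1 for the white-noise Schrödinger operator was proved, by different methods, in [DL].

## 2. Scales and the main estimate

We write $\|\cdot\|$, $\|\cdot\|_{HS}$ and $\|\cdot\|_{tr}$ for matrix norms, $\|\cdot\|_q$ for the norm of $L^q(\mathbb P)$, and $\circ$ for the entrywise product. Statements hold for large $N$. Given $t$ satisfying (1.1), put
$$\ell=\frac{\sigma W}{2t^{1/4}},\qquad I=\beta\ell t^{3/2}=\tfrac12\beta\sigma Wt^{5/4},\qquad R=\frac N\ell,\qquad \Xi=\frac{H-2}t.$$
Let $\xi_1\ge\xi_2\ge\cdots$ be the eigenvalues of $\Xi$, and put
$$T(a)=\mathbb P(\xi_1>a),\qquad J(a)=\tfrac{24}5a^{5/4}.$$
Let $d(u)$ be the minimum over $x_0$ of the Lévy distance between $\sum_x|u(x)|^2\delta_{(x-x_0)/\ell}$ and $\psi_*\,dy$.

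Call a sequence $(N,W,t)$ *admissible* if (1.1) holds, $R/I\to\infty$ and $\log R=O(\log I)$. Replacing $t$ by $at$ with $a\asymp1$ preserves admissibility and replaces $I$ by $a^{5/4}I$. We call this *rescaling*.

**Theorem 3.** *For every admissible sequence:*

1. *$T(a)=e^{-(J(a)+o(1))I}$ for each $a>0$.*
2. *$\mathbb P(\xi_2>a)\le e^{-(\frac43J(a)-o(1))I}$ for each $a>0$.*
3. *If $a=a_N\to1$, then $T(a+\frac s{6I})/T(a)\to e^{-s}$ for each $s\in\mathbb R$.*
4. *If $a=a_N\to1$, then conditionally on $\xi_1>a$, $d(u_1)\to0$ in probability.*

We prove this in Sections 3–8, where sequences are admissible except in Lemma 4.

**The random walk.** The symbol of $S$ satisfies
$$|\hat s(k)|\le\min\big\{1-c\min(W^2k^2,1),\ C/(W|k|)\big\},\qquad |k|\le\pi.$$
The two bounds come from the lower bound on $f$ and from its bounded variation. Fourier inversion gives
$$(S^w)_{xy}\le\frac C{W\sqrt w}+\frac CN,\qquad \ell\,(S^w)_{xy}=g_\tau\Big(\frac{x-y}\ell\Big)+o(1)\quad(\tau=2\sqrt t\,w).\tag{2.1}$$
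Here $g_\tau$ is the centred Gaussian density of variance $2\tau$. The second formula is uniform for $\tau$ in compact subsets of $(0,\infty)$.

Frequencies $p,q$ range over $\frac{2\pi}R\mathbb Z$ modulo $2\pi\ell$. Write $\sum'_q=R^{-1}\sum_q$, which is a Riemann sum for $\int\frac{dq}{2\pi}$. Put
$$e_p=\operatorname{diag}(e^{ipx/\ell}),\qquad \hat s_p=\hat s(p/\ell),\qquad \omega_p=\frac{1-\hat s_p}{2\sqrt t}.$$
Then
$$\omega_p\to p^2\text{ locally uniformly},\qquad\frac1{1+\omega_p}\le\frac C{1+p^2}+C\sqrt t,\qquad\sqrt t\sum\nolimits'_q|\hat s_q|\to0.\tag{2.2}$$
Indeed $\sum'|\hat s_q|\le Ct^{-1/4}\log W$. For Lipschitz $f$, Parseval's identity and Cauchy–Schwarz remove the logarithm.

## 3. Diagram bounds

Let $P_n(\lambda)=U_n(\lambda/2)$ be the Chebyshev polynomials of the second kind, so that $P_n(2\cosh\vartheta)=\sinh((n+1)\vartheta)/\sinh\vartheta$. We also write $P_n$ for $P_n(H)$.

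Expand the expectation of a product of traces by Wick's rule. Each trace is a polygon whose sides are the factors $H$. A *gluing* pairs the sides, in opposite directions if $\beta=2$ and in either direction if $\beta=1$. It produces a map, and it contributes $\prod_{\text{edges}}S$ summed over the labels of the vertices.

A *fold* is a pair of consecutive sides glued in opposite directions. It creates a leaf, and summing the label of that leaf gives $1$. Now $P_n(\lambda)=\sum_i(-1)^i\binom{n-i}i\lambda^{n-2i}$, and $\binom{n-i}i$ counts the sets of $i$ disjoint consecutive pairs. By inclusion–exclusion, replacing a factor $H^n$ by $P_n$ deletes exactly the gluings with a fold inside that factor. All remaining terms are nonnegative.

An *$n$-polynomial* is a sum $\mathcal P=\sum_{a=1}^nc_aP_a$ with $|c_a|\le1$. For an arc $B\subset\mathbb Z_N$ with $|B|\le N-W$, let $H^B$ be the band matrix on $B$ closed into a circle. It uses the entries of $H$ inside $B$ and fresh independent entries across the junction.

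**Lemma 4.** *Let $N\ge W\sqrt n$, put $\epsilon=n^{5/2}/W$, and let $\mathcal P$ be an $n$-polynomial.*

*(a) $|\mathbb E\mathcal P_{xx}|\le Cn^{-1}\exp(C\epsilon^{2/3})$.*

*(b) If $\epsilon\le1$, then $\|\mathcal P_{xx}\|_q\le C_q/n$.*

*(c) Let $A$ be diagonal with $\|A\|_{tr}\le1$ and $\|A\|\le C/W$. Let $Y=n\operatorname{Tr}\mathcal PA$ or $Y=n^2\operatorname{Tr}\mathcal PA\mathcal P^*A$. For even $q\le(2\epsilon)^{-2}$,*
$$\|Y\|_q\le C\epsilon\sqrt q\,\exp\big(C(\epsilon q)^{2/3}\big).$$

*(d) Let $\epsilon\le1$, $\rho\ge4$ and $c_a\in[0,1]$. Then*
$$\mathbb E\sum_{|y-x|>\rho W\sqrt n}|\mathcal P_{xy}|^2\le Cne^{-c\rho},\qquad\mathbb E\big\|(\mathcal P(H)-\mathcal P(H^B))\delta_x\big\|^2\le Cne^{-c\rho}.$$
*The second bound is for $x\in B$ at distance at least $\rho W\sqrt n$ from the ends of $B$.*

*Proof.* In (a)–(c), positivity lets us take $c_a=1$ and $A\ge0$. For (a) and (b) take $A=\delta_x\delta_x^*$. The $r$-th cumulant $\kappa_r$ of $Y$ is a sum over connected gluings of $r$ polygons. Each polygon has $j\in\{1,2\}$ marked corners, which carry $A$.

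Unmarked vertices have degree at least $2$. Suppress those of degree $2$. This leaves a *scheme* with $k$ edges of lengths $w_e\ge1$, with $V$ unmarked and $V'$ marked vertices, and with Euler genus $\gamma$. We have
$$2k\ge3V+jr,\qquad k-V=\gamma+V'+r-2,\qquad\gamma\le k\le3\gamma+9r.$$

There are at most $r!\,C^kk^\gamma$ schemes with given $k$ and $\gamma$. To see this, take a spanning tree and a disjoint dual spanning tree. The map is built from a plane tree by adding $\gamma$ edges, in at most $C^kk^\gamma$ ways, and then non-crossing chords of the single face, in at most $C^k$ ways. Labelling, orienting and marking the faces costs at most $r!\,C^k$.

Since $\sum w_e\le rn$, the number $\nu=rn/k$ lies in $[1,2n]$, and $1\le e^ke^{-\sum w_e/\nu}$. We insert this factor and sum the lengths freely. Each edge then carries the kernel $K_\nu=\sum_{w\ge1}e^{-w/\nu}S^w$. By (2.1),
$$\sum_yK_\nu(x,y)\le\nu,\qquad K_\nu(x,y)\le C\sqrt\nu/W.\tag{3.1}$$
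Use the first bound on a spanning forest rooted at the marked vertices, and the second on the other $k-V$ edges. The marked labels sum to at most $\|A\|^{jr-V'}$. Since $\nu^{3V-2k}\le\nu^{-jr}$ and $(n/\nu)^{jr}\le C^k$, the scheme contributes at most
$$C^kn^{jr}\|A\|^{jr-V'}\nu^V\Big(\frac{\sqrt\nu}W\Big)^{k-V}\le C^k\|A\|^{jr-V'}\Big(\epsilon\frac{r^{5/2}}{k^{5/2}}\Big)^{k-V}.$$
Summing over schemes,
$$\kappa_r\le r!\,C^r\max_{1\le V'\le jr}\big(\|A\|^{jr-V'}\epsilon^{V'+r-2}\big)\sum_{\gamma\ge0}\big(C\epsilon r^{5/2}\gamma^{-3/2}\big)^\gamma.$$
The last sum is at most $C\exp(Cr(\epsilon r)^{2/3})$. This gives (a) and (b).

In (c) we have $\|A\|\le C\epsilon$. If $j=r=1$ then $\gamma\ge1$, because a tree has two leaves. Hence, for $r\le q$,
$$\kappa_r\le r!\,C_*^r\epsilon^{\max(1,2r-2)},\qquad C_*=C\exp\big(C(\epsilon q)^{2/3}\big).$$
With $\theta=\sqrt q/(C_*\epsilon)$ we get $\sum_{r\le q}\kappa_r\theta^r/r!\le3q$. The moment–cumulant formula gives $\mathbb EY^q\le q!\,\theta^{-q}e^{3q}$, which is (c).

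For (d), expand the squares. In the second expression, labellings that stay within $\rho W\sqrt n/2$ of $x$ cancel, and the remaining cross terms have a favourable sign. So it suffices to bound the part of $\mathbb E(\mathcal P^2)_{xx}$ in which some label leaves that ball.

Now $r=1$ and $j=2$, and only one mark is pinned. A spanning tree has $k-\gamma$ edges, and $k\le3\gamma+1$. A scheme therefore contributes at most $C^k\nu(\nu^{5/2}/W)^\gamma$, and the total is at most $Cn$.

To gain $e^{-c\rho}$, weight the walk along each edge by $\exp(\mathrm{rad}/(2W\sqrt n))$, where rad is its largest distance from its starting point. On the labellings in question the product of these weights is at least $e^{c\rho}$.

The weighted kernel still satisfies (3.1) up to constants. Indeed, let $\tau_i$ be the first time the walk reaches distance $iW\sqrt n$. The exponential supermartingale gives $\mathbb Ee^{-\tau_i/\nu}\le2e^{-i}$, because $\nu\le n$ here. A walk with $\mathrm{rad}\ge(i+1)W\sqrt n$ makes a further step after $\tau_i$. By the Markov property, such walks satisfy (3.1) with an extra factor $2e^{-i}$. ∎

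The product rule for Chebyshev polynomials gives $P_n^2=\sum_{i=0}^nP_{2i}$ and
$$P_n^4=\sum_{j=0}^{2n}d_jP_{2j},\quad d_0=n+1,\quad0\le d_j\le(n+1)^2,\quad d_j=\binom{2n-j+2}2\ \text{ for }j\ge n.\tag{3.2}$$
Part (a) therefore yields
$$t^2\,\mathbb E\operatorname{Tr}P_n^4\le e^{CI}\qquad(n\le10It^{-1/2}).\tag{3.3}$$
Apply Markov's inequality with $n\sim It^{-1/2}$. For each $M$ there is then a $K\ge2$ with
$$T(K)\le e^{-MI}.\tag{3.4}$$

## 4. A local law with very small failure probability

Write
$$z=2+t\zeta,\qquad y=|\operatorname{Im}\zeta|,\qquad G=(z-H)^{-1},\qquad \Gamma=tG=(\zeta-\Xi)^{-1},\qquad\Theta=(1+\Xi^2)^{-1}.$$
Let $m=m(z)$ solve $m+1/m=z$ with $|m|<1$. With $\tilde H$ an independent copy of $H$, define the positivity-preserving map
$$\mathcal S[A]=\tilde{\mathbb E}\,\tilde HA\tilde H=\operatorname{diag}\Big(\sum_{x'}S_{xx'}A_{x'x'}\Big)+1_{\beta=1}\,S\circ A^T.$$

**Lemma 5.** *We have $\|\Theta_{xx}\|_q\le C_qt^{3/2}$ for all $q$. Moreover, fix $M$ and a compact interval $\mathcal K\subset(0,\infty)$. There is $c>0$ such that the following holds with $\varepsilon=I^{-c}$.*

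*Let $\operatorname{Re}\zeta\in\mathcal K$ and $0<y\le1$, and let $p$ be any frequency. Then $\mathcal E=\mathcal S[Ge_p]-m\hat s_pe_p$ satisfies*
$$\mathcal E^*\mathcal E+\mathcal E\mathcal E^*\preceq t\,y^{-2}(\varepsilon+Z)^2,$$
*where $Z\succeq0$ is a random diagonal matrix with $\|Z_{xx}\|_8\le e^{-2MI}$.*

*Proof.* Let $n=\lceil\tau t^{-1/2}\rceil$ with $\tau\ge1$. Split
$$\frac1{z-\lambda}=\frac{1-P_n(\lambda)^4/P_n(z)^4}{z-\lambda}+\Delta(\lambda).$$
We have $|P_n(z)|\ge ce^{c\tau}t^{-1/2}$, so
$$|\Delta(\lambda)|\le Cy^{-1}e^{-c\tau}\,tP_n(\lambda)^4.$$
By (3.2), $tP_n^4$ equals $t(n+1)$ plus $C\tau^2$ times a $4n$-polynomial.

The first term of the splitting is a polynomial in $\lambda$. We use
$$\frac{P_i(z)-P_i(\lambda)}{z-\lambda}=\sum_{a+b=i-1}P_a(z)P_b(\lambda),\qquad|P_a(z)|\le(a+1)e^{C\tau}\quad(a\le4n).$$
Its Chebyshev coefficients are therefore at most $e^{C\tau}$. Integrating against the semicircle law shows that its constant coefficient is $m+O(y^{-1}e^{-c\tau}\sqrt t)$.

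Taking $\tau=1$ and $\zeta=1+i$, Lemma 4(b) gives $\|G_{xx}-m\|_q\le C_q\sqrt t$. Since $\Theta\preceq-Ct\operatorname{Im}G$ and $|\operatorname{Im}m|\le C\sqrt t$, the first claim follows.

Now take $\tau=\delta\log I$ and $q=2\lceil I/\tau\rceil$, so that $\epsilon\asymp\tau^{5/2}/I$ in Lemma 4. Let $\mathcal X$ be one of the following:

- $|\operatorname{Tr}A(G-m)|$, with $A=\operatorname{diag}(S_{x\,\cdot})e_p$;
- $\|A^{1/2}GA^{1/2}\|_{HS}$, with $A=1_B/|B|$ and $W\le|B|\le4W$.

In both cases the contribution of $\Delta(H)$ is bounded by that of its majorant, with $|A|$ in place of $A$. Also $W^{-1/2}\le C\sqrt{t/I}$. Hence Lemma 4(c) gives
$$\mathcal X\le y^{-1}\sqrt t\,\big(Ce^{-c\tau}+CI^{-1/2}+X\big),\qquad\|X\|_q\le e^{C\tau}I^{-1/4}.$$
For small $\delta$ we have $\|X\|_q\le I^{-1/5}$, and so
$$\mathbb E\big[X^8;\,X>I^{-1/10}\big]\le I^{-q/10}\le e^{-I/(5\delta)}.$$

The first kind of $\mathcal X$ bounds the part of $\mathcal E$ that comes from the first term of $\mathcal S$. For the term present only when $\beta=1$, cut $\mathbb Z_N$ into blocks of length between $W$ and $2W$. On each block this term and its adjoint have norm at most $C\mathcal X$, where $B$ is the $W$-neighbourhood of the block. The images of the blocks have bounded overlap. Choosing $\delta$ small in terms of $M$ finishes the proof. ∎

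We will use the Helffer–Sjöstrand formula. For $h\in C_c^\infty(\mathbb R)$ there is a complex measure $\mu_h$ on $\{\operatorname{Re}\zeta\in\operatorname{supp}h,\ y\le1\}$ with $\int y^{-4}d|\mu_h|\le C$. For $\varphi$ holomorphic near this set and $\xi$ real,
$$\int\frac{\varphi(\zeta)}{\zeta-\xi}\,d\mu_h=h(\xi)\varphi(\xi),\qquad\int\varphi\,d\mu_h=0.$$

Apply this to a smooth $h\ge1_{\mathcal K}$, using Lemma 5 on a slightly larger interval with $p=0$. Then $\mathcal S[h(\Xi)]=t\int\mathcal E\,d\mu_h$. Apply Lemma 5 also at one point with $y=1$. Since the square root is operator monotone,
$$\mathcal S[1_{\mathcal K}(\Xi)]\preceq Ct^{3/2}(\varepsilon+Z),\qquad\mathcal S[\Theta]\preceq Ct^{3/2}(1+Z).\tag{4.1}$$
Here and below $Z$ denotes any matrix with the properties stated in Lemma 5. Taking the trace of the first bound, every random variable $F\in[0,1]$ satisfies
$$\mathbb E\,F\operatorname{Tr}1_{\mathcal K}(\Xi)\le CRI\,\mathbb EF+e^{-MI}.\tag{4.2}$$

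## 5. An equation for the outliers

Fix $M$, $\mathcal K$, an open interval $\mathcal I\subset\mathcal K$, and a real $h\in C_c^\infty(\mathcal I)$. Write $h=h(\Xi)$, $\Pi=1_{\mathcal I}(\Xi)$ and $\mathsf k=\operatorname{Tr}\Pi$. Let $F=F(H)\in[0,1]$ be Lipschitz, with directional derivatives
$$\partial_{\tilde H}F=\frac It\,F\operatorname{Tr}(hDh\,\tilde H),\qquad0\preceq D\preceq C,\tag{5.1}$$
where $D=D(H)$ is real if $\beta=1$. Define
$$Q_p=he_ph,\qquad\mathcal N_p=\ell\,he_p\big(S\circ(hDh)\big)h=\sum\nolimits'_q\hat s_q\,Q_{p+q}DQ_{-q},$$
$$\Omega_pQ_p=\frac{Q_p\,m(H)^{-1}-\hat s_p\,m(H)\,Q_p}{2\sqrt t}.$$
In the eigenbasis of $H$, the operation $\Omega_p$ multiplies the $(i,j)$ entry by
$$(1+o(1))\Big(\omega_p+\tfrac12\big(\sqrt{\xi_i}+\sqrt{\xi_j}\big)\Big).\tag{5.2}$$
A *word* is a product of boundedly many matrices $e_q$ and $g(\Xi)$, with $g$ in a bounded subset of $C_c^\infty(\mathcal I)$.

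**Lemma 6.** *There is $c>0$, depending only on $M$ and $\mathcal K$, such that uniformly in $p$ and in words $Y$,*
$$\big|\mathbb E\,F\operatorname{Tr}[(\Omega_pQ_p-\mathcal N_p)Y]\big|\le C\,\mathrm{err},\qquad\mathrm{err}:=I^{-c}\,\mathbb EF\mathsf k+e^{-MI}.$$

*Proof.* In $\mathbb E\,F\operatorname{Tr}(e_pHhYh)$, integrate by parts with respect to the explicit factor $H$. When the derivative hits $F$ we get $2\sqrt t\,\mathbb E\,F\operatorname{Tr}\mathcal N_pY$. This uses $\tilde{\mathbb E}[\tilde H\operatorname{Tr}(A\tilde H)]=\frac2\beta S\circ A$ for $A=hDh$, and $2I/(\beta t)=2\sqrt t\,\ell$.

For the other terms use $\partial_{\tilde H}g(\Xi)=t^{-1}\int\Gamma\tilde H\Gamma\,d\mu_g$. Put $\mathcal Z=\operatorname{Tr}((Z+Z^2)\Theta)$, so that $\mathbb E\mathcal Z\le CRIe^{-2MI}$. Note that $\Pi\preceq C\Theta$ and $\Gamma^*\Gamma\preceq Cy^{-2}\Theta$.

The derivatives of the two outer factors $h$ give
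$$\int\operatorname{Tr}\big(e_p\mathcal S[G]\Gamma Yh\big)\,d\mu_h+\int\operatorname{Tr}\big(hY\Gamma\,\mathcal S[Ge_p]\big)\,d\mu_h.$$
By Lemma 5, the main part is $\operatorname{Tr}(Q_pm(H)Y)+\hat s_p\operatorname{Tr}(m(H)Q_pY)$. In each error term $\mathcal E$ is next to a factor $h$, up to a diagonal unitary. So the error integrands are at most
$$C\sqrt t\,y^{-2}\,\mathsf k^{1/2}(\varepsilon^2\mathsf k+\mathcal Z)^{1/2}.$$

The derivative of a factor $g$ in $Y=Y_1gY_2$ gives the integrand
$$t^{-1}\tilde{\mathbb E}\operatorname{Tr}\big[(\Pi e_p\tilde H\Pi)(hY_1\Gamma\tilde H\Gamma Y_2h)\big].$$
By (4.1),
$$\tilde{\mathbb E}\|\Pi e_p\tilde H\Pi\|_{HS}^2\le Ct^{3/2}(\varepsilon\mathsf k+\mathcal Z),\qquad\tilde{\mathbb E}\|hY_1\Gamma\tilde H\Gamma\|_{HS}^2\le Ct^{3/2}y^{-4}(\mathsf k+\mathcal Z).$$
Thus every error integrand is at most $C\sqrt t\,y^{-2}(\varepsilon^{1/2}\mathsf k+\varepsilon^{-1/2}\mathcal Z)$. Take expectations, use $H-m(H)=m(H)^{-1}$ on the range of $\Pi$, and divide by $2\sqrt t$. ∎

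Next we smooth the nonlinear term. Fix $\Lambda\ge1$ and put $\chi_q=(1-|q|/\Lambda)_+$. For $x\in\mathbb R/R\mathbb Z$ define
$$Q(x)=\sum\nolimits'_q\chi_qe^{-iqx}Q_q,$$
$$\tilde{\mathcal N}_p=\int e^{ipx}Q(x)DQ(x)\,dx=\sum\nolimits'_q\chi_{p+q}\chi_q\,Q_{p+q}DQ_{-q}.$$
The Fejér kernel is nonnegative, so $Q(x)\succeq0$. Put
$$\mathsf m=\mathbb E\,F\operatorname{Tr}(\sqrt\Xi\,h^2),\qquad a_p^2=\mathbb E\,F\|Q_p\|_{HS}^2.$$

**Lemma 7.** *Suppose $\mathrm{err}=o(\mathsf m)$. Then $a_p^2\le C\mathsf m/(1+\omega_p)$ for all $p$. For fixed $p_0$ and $|p|\le p_0$,*
$$\mathbb E\,F\|\mathcal N_p-\tilde{\mathcal N}_p\|_{tr}\le\big(C_{p_0}\Lambda^{-1/2}+o(1)\big)\mathsf m.$$

*Proof.* Lemma 6 with $Y=Q_p^*$, together with (5.2), gives
$$(1+\omega_p)a_p^2\le C\sum\nolimits'_q|\hat s_q|\,a_{p+q}a_q+o(\mathsf m).$$
Let $a_*^2$ be the maximum over $p$ of the left side. Trivially $a_q^2\le C\mathsf m$, so the terms with $|q|\le q_0$ contribute at most $Cq_0\mathsf m$. By Cauchy–Schwarz and (2.2), the other terms contribute at most $(Cq_0^{-1/2}+o(1))a_*^2$. Taking $q_0$ large gives $a_*^2\le C\mathsf m$.

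The second quantity is at most $C\sum'_q|\hat s_q-\chi_{p+q}\chi_q|\,a_{p+q}a_q$. Split this sum at $|q|=\sqrt\Lambda$ and use (2.2). ∎

## 6. Two outliers: proof of Theorem 3(2)

**Lemma 8.** *If $D\preceq1$ and $h(\xi)^2\le\kappa\xi^{1/4}$ for a constant $\kappa<4$, then $\mathsf m\le C\,\mathrm{err}$.*

*Proof.* Otherwise $\mathrm{err}=o(\mathsf m)$ along a subsequence, and Lemma 7 applies. For $|p|\le p_0$ put $\rho=(p^2+\sqrt\Xi)^{-1/2}$, cut off smoothly outside $\operatorname{supp}h$. Put $b_p=\sqrt\Xi\,h^2\rho^2$.

Use Lemma 6 with $Y=\rho Q_p^*\rho$. By (5.2) and the AM–GM inequality, $\operatorname{Tr}[(\Omega_pQ_p)Y]\ge(1-o(1))\|Q_p\|^2_{HS}$.

For $A\succeq0$ and any matrix $X$ we have $|\operatorname{Tr}AX|\le\frac12\operatorname{Tr}A(|X|+|X^*|)$. Applying this with $A=\rho Q(x)DQ(x)\rho$ gives
$$|\operatorname{Tr}\tilde{\mathcal N}_pY|\le\tfrac12\operatorname{Tr}\big[\tilde{\mathcal N}_0\,\rho\big(\pi(Q_p^*Q_p)+\pi(Q_pQ_p^*)\big)\rho\big].$$
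Here $\pi$ is a polynomial with $\sqrt s\le\pi(s)\le\sqrt s+\eta$ on $[0,\sup h^4]$.

Lemmas 6 and 7 at frequency $0$ let us replace $\tilde{\mathcal N}_0$ by $\sqrt\Xi\,h^2$ under the expectation. The resulting trace is at most $\|b_p\|_{HS}\|Q_p\|_{HS}+\eta\operatorname{Tr}b_p$. Let $N\to\infty$, then $\Lambda\to\infty$, then $\eta\to0$. With Cauchy–Schwarz we obtain
$$a_p^2\le\mathbb E\,F\operatorname{Tr}b_p^2+o(\mathsf m)\qquad(|p|\le p_0).$$

Finally use Lemma 6 with $p=0$ and $Y=1$, and the integral $\int(p^2+\sqrt\xi)^{-2}\frac{dp}{2\pi}=\frac14\xi^{-3/4}$. This gives
$$(1-o(1))\mathsf m\le\sum\nolimits'_q|\hat s_q|a_q^2\le\tfrac14\mathbb E\,F\operatorname{Tr}(\Xi^{1/4}h^4)+\Big(\frac C{p_0}+o(1)\Big)\mathsf m.$$
The first term on the right is at most $\frac\kappa4\mathsf m$. For large $p_0$ this is a contradiction. ∎

Take $M=7$ and $K$ as in (3.4). Fix a small $\eta>0$ and $\kappa<4$. Let $\theta$ be smooth and vanish below $\eta$, with $\theta'$ supported in $[\eta,1]$ and $0\le\theta'\le\kappa\xi^{1/4}$. Put
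$$F=\exp\big(I\min\{\operatorname{Tr}\theta(\Xi)-2\theta(1),\,0\}\big).$$

Choose open intervals $[\eta,K]\subset\mathcal I_0\Subset\mathcal I_1\Subset\cdots\subset\mathcal K=[\eta/2,2K]$. Let $\mathsf k_i$ count the eigenvalues of $\Xi$ in $\mathcal I_i$. Choose $h$ supported in $\mathcal I_{i+1}$ with $h^2\le\kappa\xi^{1/4}$, and with equality on $\mathcal I_i$. Then (5.1) holds with $D\preceq1$, so Lemma 8 gives
$$\mathbb EF\mathsf k_i\le C\big(I^{-c}\,\mathbb EF\mathsf k_{i+1}+e^{-7I}\big).$$

The exponent $c$ does not depend on $i$. After boundedly many steps, (4.2) yields $\mathbb EF\mathsf k_0\le\frac12\mathbb EF+Ce^{-7I}$. Splitting according to the position of $\xi_1$, we also have
$$\mathbb EF\le e^{-2\theta(1)I}+\mathbb EF\mathsf k_0+T(K).$$
Therefore
$$\mathbb P(\xi_2>1)\le\mathbb EF\le2e^{-2\theta(1)I}+Ce^{-7I}.$$
We can take $2\theta(1)$ arbitrarily close to $\frac{32}5=\frac43J(1)$. Rescaling proves Theorem 3(2).

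## 7. The soliton and the upper bound

Let $Q_*=6\psi_*=\frac32\operatorname{sech}^2(x/2)$. It satisfies
$$-Q_*''+Q_*=Q_*^2,\qquad\int Q_*=\int Q_*^2=6,\qquad\int Q_*^3=\tfrac{36}5.$$
Up to translation it is the only nonzero, nonnegative solution in $L^1\cap L^2$. Indeed, such a solution equals $\frac12e^{-|\cdot|}*Q^2$. It is therefore smooth and decays together with its derivative, so $Q'^2=Q^2-\frac23Q^3$.

**Lemma 9.** *Let $\psi_n$ be probability densities on circles of diverging length, bounded in the Sobolev space $H^{1/3}$. Suppose $\alpha_n\to1$ and $\nu_n:=\int\psi_n^2\to\nu$. Put*
$$r_n=\nu_n(\alpha_n\psi_n-\psi_n'')-\alpha_n\psi_n^2,$$
*and suppose $\sum'_{|p|\le p_0}|\hat r_n(p)|^2\to0$ for every $p_0$. Then $\nu\le1/6$. If $\nu=1/6$, suitable translates of $\psi_n$ converge to $\psi_*$ in $L^1$.*

*Proof.* Assume $\nu>0$. Average $\psi_n$ over windows of a small fixed length. By the Sobolev bound, the result has squared $L^2$ norm at least $\nu/2$. It has integral $1$, so it is at least $\nu/2$ somewhere. Translate that point to $0$.

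Any subsequence has a further subsequence that converges in $L^2_{loc}$ to some $\psi\ne0$, with $\int\psi\le1$ and $\psi\in L^2$. Since $|\hat r_n(p)|\le C(1+p^2)$, we have $r_n\to0$ as distributions. So $\psi/\nu$ is a translate of $Q_*$, and $6\nu=\int\psi\le1$. In case of equality, Scheffé's lemma gives convergence in $L^1$. ∎

**Lemma 10.** *Let $a=a_N\to1$ and $0<\kappa\le6$. Suppose that $T(a)\ge e^{-5I}$ and that, uniformly for $0\le s\le I/10$,*
$$T(a-s/I)\le e^{(\kappa+o(1))s}\,T(a).$$
*Then $\kappa=6$. Moreover, for all fixed $s,\eta>0$,*
$$\mathbb P\big(a-s/I<\xi_1<a,\ d(u_1)>\eta\big)=o(T(a)).$$

*Proof.* **The weight.** Take $M=7$ and $K$ as in (3.4). Let $h=1$ on $[0.95,K]$, with support in $\mathcal I=(0.9,K+1)$. Let $\bar\xi$ be the point of $[0.95,a]$ nearest to $\xi_1$, and put
$$F=e^{200I(\bar\xi-a)}.$$
Then (5.1) holds with $D=\varkappa\,u_1u_1^*$, where $\varkappa=200\cdot1\{0.95<\xi_1<a\}$.

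Let $\mathcal G=\{\xi_2\le0.9,\ 0.95<\xi_1\le K\}$. Since $\frac43J(0.9)>5.5$, we have $\mathbb E[F;\mathcal G^c]\le3e^{-5.5I}$. On the other hand, $\mathbb EF\ge T(a)\ge e^{-5I}$.

For bounded $p$, the traces in Lemma 6 are at most $C\operatorname{Tr}\Theta+C\ell\sum_x\Theta_{xx}^2$, and so is $\mathsf k$. By Lemma 5 this quantity has $L^q$ norm at most $C_qRI^2$. By Hölder's inequality, $\mathcal G^c$ contributes $o(\mathbb EF)$ to all these expectations. In particular $\mathsf m\asymp\mathbb EF$ and $\mathrm{err}=o(\mathsf m)$.

Write $\mathbf E[\,\cdot\,]=\mathbb E[F\,\cdot\,;\mathcal G]/\mathbb E[F;\mathcal G]$. By hypothesis,
$$\mathbb EF\le e^{-9I}+\int_0^{I/10}200e^{-200s}\,T(a-s/I)\,ds\le\Big(\frac{200}{200-\kappa}+o(1)\Big)T(a).$$
Hence
$$\mathbf E\varkappa=200\big(1-T(a)/\mathbb EF\big)+o(1)\le\kappa+o(1).\tag{7.1}$$
The same integral shows that $(1-\xi_1)_+\to0$ in probability under $\mathbf E$.

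**The scalar equation.** On $\mathcal G$ we have $Q(x)=\psi(x)u_1u_1^*$. Here the probability density $\psi$ is the Fejér smoothing of $\sum_x|u_1(x)|^2\delta_{x/\ell}$. Put
$$\alpha=\sqrt{\xi_1},\qquad\hat\psi_p=\int e^{ipx}\psi,\qquad\nu_p=\int e^{ipx}\psi^2.$$
Let $|p|\le p_0$ and $p'\in\{0,p\}$. For fixed $\Lambda$, Lemmas 6 and 7 give
$$\mathbf E\big[(p'^2+\alpha)\hat\psi_{p'}Y\big]=\mathbf E[\varkappa\,\nu_{p'}Y]+O(\Lambda^{-1/2}\|Y\|_\infty)+o(1).\tag{7.2}$$
This holds for every continuous function $Y$ of the bounded variables $p,\alpha,\hat\psi_p,\nu_0,\nu_p$. Indeed, on $\mathcal G$, polynomials in these variables and their conjugates are given by combinations of words whose coefficients have bounded total variation. The Weierstrass theorem covers the general case.

Put
$$r_p=\nu_0(p^2+\alpha)\hat\psi_p-\alpha\nu_p,\qquad Y_0=\frac{\bar r_p}{(1+\nu_0)^2}.$$
Use (7.2) with $(p',Y)=(p,\nu_0Y_0)$ and with $(p',Y)=(0,\nu_pY_0)$. Both test functions are bounded independently of $\Lambda$, and the main terms on the right coincide. Subtracting,
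$$\mathbf E\frac{|r_p|^2}{(1+\nu_0)^2}\le C_{p_0}\Lambda^{-1/2}+o(1).$$

**Conclusion.** Now let $\Lambda\to\infty$ sufficiently slowly. Lemma 7 gives $\mathbf E|\hat\psi_p|^2\le C/(1+p^2)$, so $\|\psi\|_{H^{1/3}}$ is tight. Together with $|\hat\psi_p|\le1$, it also shows that $\nu_0$ is uniformly integrable.

On $\{\varkappa\ne0\}$ we have $\alpha\to1$ in probability. Lemma 9 therefore gives $\mathbf E\,\varkappa(\nu_0-\frac16)_+\to0$. By (7.2) with $p'=0$ and $Y=1$, and by (7.1),
$$1-o(1)\le\mathbf E\alpha=\mathbf E\varkappa\nu_0+o(1)\le\tfrac16\mathbf E\varkappa+o(1)\le\tfrac\kappa6+o(1).$$
Thus $\kappa=6$ and $\mathbf E\,\varkappa|\nu_0-\frac16|\to0$.

By the equality case of Lemma 9, $d(u_1)\to0$ in probability under $\mathbf E$ on the event $\{\xi_1<a\}$. The last claim follows, because $F\ge e^{-200s}$ when $\xi_1>a-s/I$, and $\mathbb EF\le CT(a)$. ∎

**The upper bound in Theorem 3(1).** Suppose that $T(1)\ge e^{-(1-2\eta)J(1)I}$ along a subsequence, for some small $\eta>0$. Let $a_N$ maximize $T(a)e^{(1-\eta)J(a)I}$ on $[0,1]$. The maximum is at least $e^{\eta J(1)I}$, so $a_N$ stays away from $0$.

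Rescale so that $a_N=1$. Then $T(1)\ge e^{-J(1)I}$ and $T(1-s/I)\le e^{6(1-\eta)s}\,T(1)$ for $0\le s\le I$. This contradicts Lemma 10. After rescaling, we conclude that
$$T(a)\le e^{-(J(a)-o(1))I}\qquad(a>0).\tag{7.3}$$

## 8. The lower bound and the end of the proof of Theorem 3

**Lemma 11.** *For each $\eta>0$,*
$$t\sum_{j:\ |j\sqrt t/I-6|\le\eta}e^{-2\sqrt t\,j}\;\mathbb E\operatorname{Tr}P_{2j}\ \ge\ e^{-(24/5+\eta)I}.$$

*Proof.* By Section 3, $\mathbb E\operatorname{Tr}P_{2j}$ is a sum of nonnegative terms, indexed by rooted one-face schemes of total length $j$. We first count cubic maps with any number of faces, and then merge the faces.

**Types.** Consider the measure
$$\pi(dx,dy,d\tau)=\tfrac5{36}\,Q_*(x)^2\,e^{-\tau}g_\tau(x-y)\,Q_*(y)^2\,dx\,dy\,d\tau.$$
The kernel of $(1-\partial^2)^{-1}$ is $\int_0^\infty e^{-\tau}g_\tau\,d\tau$. So $\pi$ is a probability measure, both of its spatial marginals are $\frac5{36}Q_*^3$, and $\int\tau\,d\pi=\frac5{36}\int Q_*^2=\frac56$.

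Cut $[-A,A]$ and $[1/A,A]$ into cells of length $\delta$. A *type* $\omega=(c,c',\tau)$ consists of two spatial cells and one time cell. We identify cells with their midpoints. Let $\pi_\omega$ be the masses of the types, normalized to sum to $1$. Choose multiples of three $k_\omega\sim\frac{72}5I\pi_\omega$, and put $k=\sum k_\omega$.

Below, $\approx$ means equality up to a factor $e^{\eta'k}$, where $\eta'\to0$ as $N\to\infty$, then $\delta\to0$, then $A\to\infty$.

**Counting.** A *configuration* consists of $k$ labelled directed edges together with:

- a type for each edge, with $k_\omega$ edges of type $\omega$;
- a partition of the $n_c$ half-edges in each cell $c$ into cyclically ordered triples, which are the vertices;
- if $\beta=1$, a choice of twist for each edge.

Its weight is the sum of $\prod_ee^{-2\sqrt tw_e}(S^{w_e})_{x_ey_e}$ over all vertex labels and edge lengths for which $x/\ell$ and $2\sqrt t\,w$ lie in the prescribed cells. By (2.1), the weight is
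$$\approx(\delta\ell)^{2k/3}\prod_\omega\Big(\frac{\delta\,e^{-\tau}g_\tau(c-c')}{2\sqrt t\,\ell}\Big)^{k_\omega}.$$
By Stirling's formula there are $\approx\prod_\omega\pi_\omega^{-k_\omega}$ assignments of types. The number of partitions into triples is
$$\prod_c\frac{n_c!}{(n_c/3)!\,3^{n_c/3}}\approx\prod_c\big(4I\delta\,Q_*(c)^3/e\big)^{2n_c/3}.$$

Multiply these three quantities and the $(2/\beta)^k$ choices of twists. Divide by
$$k!\,2^k(2/\beta)^{2k/3},\tag{8.1}$$
which bounds the number of ways to label and direct the edges and to orient the vertices. The factors $Q_*$, $e^{-\tau}g_\tau$ and $\delta$ cancel. Since $2k\sim\frac{36}5\cdot4I$, the result is
$$\approx\Big[\frac{(8I/(\beta e))^{1/3}}{2\sqrt t\,\ell^{1/3}}\Big]^k=e^{-k/3}\approx e^{-24I/5}.$$

**There are few faces.** Fix the types, and choose the triples and twists uniformly. Follow a face from a given side, revealing vertices as they are met. Every cell contains at least $c_0k$ half-edges, where $c_0=c_0(A,\delta)>0$. So the first $r\le k^{1/3}$ steps reveal a cycle with probability at most $Cr^2/k$, and without a cycle the face cannot close.

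The expected number of faces is therefore at most $2k/r+Cr^2$, which is $O(k^{2/3})$ for $r=\lfloor k^{1/3}\rfloor$. At least half of the configurations have $O(k^{2/3})$ faces. We keep only these.

**Merging the faces.** As long as there are two faces, subdivide a side of each and join the two new vertices by an edge through these faces. This merges the two faces and preserves orientability. When one face remains, subdivide an edge and attach a pendant root edge.

Put all new vertices in one fixed spatial cell, and all new or subdivided edges in one fixed time cell. Each merge multiplies the weight by at least $c\ell^2(\sqrt t\ell)^{-3}\ge c/I$. The root multiplies it by at least $c\ell^2(\sqrt t\ell)^{-2}=c/t$.

Only $O(k^{2/3})$ edges are affected. So each resulting scheme, with its cells, arises from at most $e^{o(k)}$ times (8.1) configurations. Its total length is as close as we wish, in ratio, to $\frac56k/(2\sqrt t)\sim6I/\sqrt t$. ∎

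**The lower bound in Theorem 3(1).** Take $n=\lceil(3+\eta)It^{-1/2}\rceil$. In (3.2) we have $d_j\ge1/t$ for every $j$ in Lemma 11. Hence
$$t^2\,\mathbb E\operatorname{Tr}P_n^4\ge e^{(36/5-3\eta)I}.$$

Since $H$ and $-H$ have the same law, we may keep only the nonnegative eigenvalues $2+t\xi$. For $\xi>K$ we have $P_n\le e^{-n\sqrt{tK}/2}P_{2n}$. By (3.3), these eigenvalues contribute at most $1$ if $K$ is large. For $\xi\le K$,
$$t^2P_n(2+t\xi)^4\le CI^4(1+\xi^2)^{-1}e^{4n\sqrt{t\xi_+}}.$$
Therefore
$$\mathbb E\Big[\operatorname{Tr}\Theta\cdot\exp\big((12+4\eta)I\sqrt{\min((\xi_1)_+,K)}\big)\Big]\ge e^{(36/5-4\eta)I}.$$

Split the range of $\xi_1$ into short intervals. Use Hölder's inequality, the bound $\|\operatorname{Tr}\Theta\|_q\le C_qRI$, and (7.3). The function $12\sqrt\xi-J(\xi)$ has its unique maximum $\frac{36}5$ at $\xi=1$. So for fixed $\delta>0$ and small $\eta$, the values with $|\xi_1-1|\ge\delta$ are negligible. It follows that
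$$\liminf I^{-1}\log T(1-\delta)\ge\tfrac{36}5-12\sqrt{1+\delta}.$$
This holds for every admissible sequence. Rescale and let $\delta\to0$ to complete the proof of (1).

**Proof of (3).** Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality [E] states that for a Gaussian measure $\gamma$, convex sets $A,B$ and $s\in[0,1]$,
$$\Phi^{-1}\big(\gamma(sA+(1-s)B)\big)\ge s\,\Phi^{-1}(\gamma(A))+(1-s)\,\Phi^{-1}(\gamma(B)).$$
Since $\xi_1$ is a convex function of $H$, the function $g(a)=\Phi^{-1}(1-T(a))$ is concave.

By (1), $g/\sqrt{2I}\to\sqrt J$ pointwise on $(0,\infty)$. When concave functions converge to a $C^1$ function, their one-sided derivatives converge locally uniformly. Since $-\frac d{dg}\log(1-\Phi(g))\sim g$ as $g\to\infty$, we obtain
$$-(\log T)'(a)=(J'(a)+o(1))\,I\quad\text{locally uniformly on }(0,\infty).\tag{8.2}$$
As $J'(1)=6$, this proves (3).

**Proof of (4).** By (1) and (8.2), Lemma 10 applies at $a+s/I$ with $\kappa=6$. So
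$$\mathbb P\big(a<\xi_1<a+s/I,\ d(u_1)>\eta\big)=o(T(a)).$$
By (3), $T(a+s/I)\sim e^{-6s}T(a)$. Let $s\to\infty$. This completes the proof of Theorem 3. ∎

## 9. Proof of Theorem 1

The parameter $t$ satisfies (1.1). Moreover $I=\frac5{24}\mathcal L$ and $N/\ell=e^{J(1)I+O(\log I)}$.

**Independent circles.** Put $L=\lceil I^{20}\ell\rceil$. Cut $\mathbb Z_N$ into $\mathsf n=\lfloor N/L\rfloor$ arcs. All have length $L$, except one whose length is in $[L,2L)$. Let $\mathcal C$ be the set of cut points, and put $H'=\bigoplus_BH^B$. Define $H''$ in the same way, cutting at the midpoints of these arcs.

Theorem 3 applies to each small circle. The boundedly many circles of exceptional length have no eigenvalue above $2+0.9t$, with probability tending to $1$.

From now on $T$ and $\xi_j$ refer to a circle of length $L$. Define $a$ by $\mathsf n\,T(a)=1$, and put $E_N=2+ta$. By Theorem 3,
$$a\to1,\qquad\mathsf n\,T\big(a+\tfrac s{6I}\big)\to e^{-s},\qquad\mathsf n\,\mathbb P(\xi_2>0.9)\le e^{-cI}.\tag{9.1}$$
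The summands of $H'$ are independent, and $6I=5\mathcal L/4$. So (9.1) and Theorem 3(4) give both claims of Theorem 1 for $H'$, with distances measured on the small circles. It remains to compare $H$ with $H'$.

**A local function of $H$.** Take an odd $n\sim t^{-1/2}$ and put
$$\phi(\xi)=t\sum_{j=0}^nP_j(2+t\xi).$$
This function is at most $\phi(0)$ on $(-\infty,0]$ and increases on $[0,\infty)$. Both $\phi$ and $\phi'$ are $\asymp1$ on $[\frac12,2]$. Let $X=\phi(\Xi)$, and define $X'$ and $X''$ in the same way from $H'$ and $H''$.

Apply Lemma 4(d) with $\rho\asymp I^2$, and use $Nt^{3/2}\le e^{CI}$. Outside an event of probability $e^{-cI^2}$, the following hold up to errors of norm at most $e^{-I}$:

- Each of $X,X',X''$ has bandwidth $I^2\ell$ on its own circles.
- The columns of $X$ and $X'$ agree at distance more than $I^2\ell$ from $\mathcal C$.
- The columns of $X$ and $X''$ agree at distance more than $I^2\ell$ from the cuts of $H''$.

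Since $\mathsf nT(2)\to0$, we have $\|X'\|,\|X''\|\le C$ with probability tending to $1$. Then also $\|X\|\le C$.

Put $\chi=\big(1-\operatorname{dist}(\cdot,\mathcal C)/(I^{10}\ell)\big)_+$ and $U=\operatorname{supp}\chi$. Viewing a banded matrix as block tridiagonal, we get
$$\|[X,\chi]\|+\|[X',\chi]\|\le CI^{-8}.\tag{9.2}$$

**No extreme eigenvector lives near a cut.** Fix $s$ and put $\mu_s=\phi(a-s/I)$. We claim that with probability tending to $1$,
$$1_UX1_U\preceq\mu_s,\qquad1_UX'1_U\preceq\mu_s.\tag{9.3}$$

The set $U$ meets each small circle in one arc of length at most $3I^{10}\ell$. Take $\lfloor I^9\rfloor$ translates of this arc at mutual distance at least $I^{10}\ell$. Let $\mathcal A_i$ be the event that the compression of the circle's matrix to the $i$-th translate has an eigenvalue above $\mu_s$.

These events have equal probability, and each implies $\xi_1>a-s/I$. By approximate bandedness, any two of them together imply $\xi_2>0.9$. Hence
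$$\mathbb P(\mathcal A_1)\le2I^{-9}\,T(a-s/I)+\mathbb P(\xi_2>0.9)+e^{-cI^2}=o(1/\mathsf n).$$
This proves the claim for $X'$ and $X''$, for every $s$. It follows for $X$, because $\|1_U(X-X'')1_U\|\le e^{-I}$.

**Matching the eigenpairs.** Let $u$ be a unit eigenvector of $X$ with eigenvalue $\mu\ge\mu_s$. Apply (9.3) with $s+1$, and then (9.2):
$$\frac cI\|\chi u\|^2\le\langle\chi u,(\mu-X)\chi u\rangle=\langle\chi u,[\chi,X]u\rangle\le CI^{-8}\|\chi u\|.$$
So $\|\chi u\|\le CI^{-7}$, and therefore $\|(X-X')u\|\le CI^{-7}$. The same holds for eigenvectors of $X'$.

Fix $j$. For large $s$, the top $j$ eigenvalues of $X'$ exceed $\mu_{s-1}$ with probability close to $1$. Apply the min–max principle first with the eigenvectors of $X'$ and then with those of $X$. This gives $|\lambda_j(X)-\lambda_j(X')|\le C_jI^{-7}$, and hence
$$\lambda_j(H)-\lambda_j(H')=o(t/I).$$

By the Poisson limit for $H'$, the top $j+1$ eigenvalues of $X'$ are separated by at least $I^{-2}$, with probability tending to $1$. So $u_j(H)$ and $u_j(H')$ differ by $o(1)$ in norm, up to a phase. Their mass near $\mathcal C$ is $o(1)$, so it does not matter on which circle distances are measured. This proves Theorem 1. ∎

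## 10. Proof of Theorem 2

Now take $n=\lceil t^{-1/2}\rceil$, $\phi(\xi)=tP_n(2+t\xi)^2$ and $X=\phi(\Xi)\succeq0$. For $a>0$ put
$$\mathcal D(a)=\frac{\mathbb E\#\{j:\xi_j>a\}}{Nt^{3/2}},\qquad\Psi(a)=\frac{\mathbb E\operatorname{Tr}(X-\phi(a))_+^2}{Nt^{3/2}}.$$
Say that a function *has rate $J$* if it equals $e^{-(J(a)+o(1))I}$ for all $a>0$. Since $Nt^{3/2}\asymp I^{6/5}N/W^{6/5}$, it suffices to show that $\mathcal D$ has rate $J$.

For integer $q$ we have $X^{2q}\preceq C_qt^2(P_n^4+P_{qn}^4)$. So (3.2) and Lemma 4(b) bound both $\mathbb E\operatorname{Tr}X^{2q}$ and $\|\operatorname{Tr}X^2\|_q$ by $C_qNt^{3/2}$. Hölder's inequality and the symmetry $H\mapsto-H$ give
$$c_\delta\,\mathcal D(a+\delta)\le\Psi(a)\le C_q\mathcal D(a)^{1-1/q},\qquad\frac{T(a)}{Nt^{3/2}}\le\mathcal D(a)\le C_qT(a)^{1-1/q}.$$
Thus $\mathcal D$ has rate $J$ if and only if $\Psi$ does. By Theorem 3, both do for admissible sequences.

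It remains to remove the upper bound on $N$. Put $b=\lceil I^3\ell\rceil$ and $b'=\lceil I^2\ell\rceil$. The hypothesis gives $N\gg b$. For an arc $B$ of length $b$, let $X_B=1_BX1_B$ and
$$\Psi^b(a)=\frac{\mathbb E\operatorname{Tr}(X_B-\phi(a))_+^2}{bt^{3/2}}.$$
We compare $\Psi$ and $\Psi^b$ on any circle of length at least $2b$. Restricting to disjoint arcs and using convexity gives $\Psi\ge\frac12\Psi^b$.

For the converse, sum over all arcs of the two lengths and form
$$\frac1{b-b'}\Big(\sum_{|B|=b}X_B-\sum_{|B'|=b'}X_{B'}\Big).$$
This matrix agrees with $X$ at distances up to $b'$ from the diagonal. Its other entries are those of $X$ multiplied by numbers in $[0,1]$. Since $X_{B'}\succeq0$, Lemma 4(d) gives
$$X\preceq\frac b{b-b'}\cdot\frac1b\sum_{|B|=b}X_B+\mathcal R,\qquad\mathbb E\|\mathcal R\|_{HS}^2\le Nt^{3/2}e^{-cI^2}.$$

Because $\frac1b\sum_B1_B=1$, Jensen's trace inequality gives $\operatorname{Tr}\varphi(\frac1b\sum_BX_B)\le\frac1b\sum_B\operatorname{Tr}\varphi(X_B)$ for convex $\varphi$ with $\varphi(0)=0$. The map $A\mapsto\|(A-\mu)_+\|_{HS}$ is monotone and $1$-Lipschitz in the Hilbert–Schmidt norm. Hence, for each fixed $\delta\in(0,a)$,
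$$\Psi(a)^{1/2}\le C\,\Psi^b(a-\delta)^{1/2}+e^{-cI^2}.$$
So $\Psi$ has rate $J$ if and only if $\Psi^b$ does.

Finally, by the second bound in Lemma 4(d), $(\Psi^b)^{1/2}$ changes by at most $e^{-cI^2}$ when $\mathbb Z_N$ is replaced by a circle of length $2b$. That circle is admissible. Therefore $\mathcal D$ has rate $J$. Since $J(1)I=\frac{12}5\beta\sigma Wt^{5/4}$, Theorem 2 follows. ∎
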